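\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmAW}{Theorem AW}
\newtheorem*{thmLY}{Theorem LY}
\newtheorem*{thmKKLM}{Theorem KKLM}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\e}{\varepsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\oX}{\overline X}
\newcommand{\ssm}{\smallsetminus}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Leb}{Leb}

\title[Matrices with a prescribed Dirichlet constant]{The Hausdorff dimension of matrices\\ with a prescribed Dirichlet constant}
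\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Dirichlet constant $\Theta(A)$ of a real $m\times n$ matrix records the factor by which Dirichlet's theorem can be improved for $A$. For $m+n\ge3$ and arbitrary norms we prove that every level set $\{\Theta=c\}$ has the same Hausdorff dimension as $\{\Theta\le c\}$, and that this dimension increases strictly with $c$, from $mn-\frac{mn}{m+n}$ to $mn$. For the supremum norms we find the exact order of the codimension as $c\to1$, and we show that the Dirichlet improvable matrices which are neither badly approximable nor singular form a set of full dimension. The proofs rest on a specification property of high entropy measures for the diagonal flow on the space of lattices, obtained by steering orbits along the centralizer of the flow.
\end{abstract}
\maketitle

\section{Introduction}

Let $\{a_t\}$ be a flow on a space $X$ with an ergodic probability measure $\mu$, and let $\{K_r\}_{r\ge 0}$ be a nested family of targets with $\mu(K_0)=0$. A dynamical Borel--Cantelli lemma describes how fast a typical orbit approaches $K_0$. The orbits which eventually stay away from $K_0$ form a null set, and they can be sorted by the value of $r$ at which they stop. The \emph{multifractal problem} is to find the Hausdorff dimension of each of the resulting classes. We study this problem for the targets which govern improvements to Dirichlet's theorem.

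Fix $m,n\in\N$ and norms on $\R^m$ and $\R^n$. Put $d=m+n$ and $M=M_{m,n}(\R)$. The \emph{Dirichlet constant} of $A\in M$ is
$$\Theta(A):=\limsup_{t\to\infty}\ t\cdot\min\big\{\|Aq-p\|^m : p\in\Z^m,\ q\in\Z^n,\ 0<\|q\|^n\le t\big\}.$$
Let $X=\SL_d(\R)/\SL_d(\Z)$ be the space of unimodular lattices, with Haar probability measure $\mu$, and set
$$a_t=\begin{pmatrix}e^{t/m}I_m&0\\0&e^{-t/n}I_n\end{pmatrix},\qquad u_A=\begin{pmatrix}I_m&A\\0&I_n\end{pmatrix},\qquad \Lambda_A=u_A\Z^d.$$
Denote by $\ell(\Lambda)$ the length of a shortest nonzero vector of $\Lambda$ for the norm $\max(\|x\|,\|y\|)$ on $\R^m\times\R^n$. The Dani correspondence reads
\begin{equation}\label{dani}
\Theta(A)=\limsup_{t\to\infty}\ell(a_t\Lambda_A)^d .
\end{equation}
Thus $\Theta(A)\le\theta:=\max_X\ell^d$, which is Dirichlet's theorem. For the supremum norms $\theta=1$. One calls $A$ \emph{Dirichlet improvable} if $\Theta(A)<\theta$, \emph{singular} if $\Theta(A)=0$, and \emph{badly approximable} if $\{a_t\Lambda_A\}_{t\ge0}$ is bounded. The relevant targets are the compact sets
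$$K_r:=\{\Lambda\in X:\ell(\Lambda)\ge e^{-r}\theta^{1/d}\}.$$

The two ends of the interval $[0,\theta]$ are well understood. Almost every $A$ has $\Theta(A)=\theta$, a fact which goes back to Davenport and Schmidt \cite{DS}; see \cite[\S1]{AW} for general norms. For the supremum norms this has been refined to a zero-one law. The case $d=2$ is due to Kleinbock and Wadleigh \cite{KW}, and Kleinbock and Yu \cite{KY} converted it into a Borel--Cantelli lemma for $\{K_r\}$ by computing $\mu(K_r)$. The general case is due to Kleinbock, Str\"ombergsson and Yu \cite{KSY} and Str\"ombergsson and Yu \cite{SY}. At the other end, for $d\ge3$ the singular matrices have Hausdorff dimension
$$D_0:=mn-\frac{mn}{m+n},$$
by the work of Cheung \cite{Ch}, Cheung and Chevallier \cite{CC}, Kadyrov, Kleinbock, Lindenstrauss and Margulis \cite{KKLM}, and Das, Fishman, Simmons and Urba\'nski \cite{DFSU}.

Much less is known in between. After results of Akhunzhanov and Shatskov \cite{AS}, Schleischitz \cite{Sc} and others, the range of $\Theta$ was determined in \cite{AW}.

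\begin{thmAW}[Agin--Weiss]
If $d\ge3$, then for every $c\in[0,\theta]$ the set $\{\Theta=c\}$ is uncountable and dense in $M$.
\end{thmAW}

Lower bounds for the dimension of these level sets are known in special cases, see \cite{Sc}. For the sublevel sets, put
$$D(c):=\dim\{A\in M:\Theta(A)\le c\},$$
where $\dim$ is Hausdorff dimension. How $D(c)$ depends on $c$ is asked in \cite[Question 5.5]{DFSU}. For vectors it is studied in \cite{CC,YZ}, and for the supremum norms Kleinbock and Mirzadeh \cite{KMi2} proved that $D(c)<mn$ when $c<1$.

From now on we assume that $d\ge3$. Our main result covers all values of $c$ and all norms.

\begin{thm}\label{main}
\begin{enumerate}
\item[(a)] For every $c\in[0,\theta]$ and every nonempty open $O\subset M$,
$$\dim\{A\in O:\Theta(A)=c\}=D(c).$$
\item[(b)] The function $D$ is strictly increasing and right continuous on $[0,\theta]$. In particular $D_0<\dim\{\Theta=c\}<mn$ for $0<c<\theta$.
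\item[(c)] For $0<c<\theta$, the badly approximable matrices with $\Theta(A)=c$ form a set of dimension greater than $D_0$.
\end{enumerate}
\end{thm}

Near the top of the interval, $D$ is controlled by the volume of the sets $K_r$. We write $P\ll Q$ or $P=O(Q)$ if $|P|\le CQ$ for a constant $C$, and $P\asymp Q$ if $P\ll Q\ll P$. Unless we say otherwise, $C$ depends only on $m$, $n$ and the norms.

\begin{thm}\label{top}
For arbitrary norms $mn-D(c)\ll\theta-c$. For the supremum norms,
$$mn-D(c)\asymp(1-c)^{\frac{d^2+d-4}{2}}\Big(\log\frac1{1-c}\Big)^{\frac{d(d-1)}2}\qquad\text{as }c\to1^-.$$
\end{thm}

The first assertion shows that Dirichlet improvable matrices have full dimension for all norms; for $(m,n)=(2,1)$ this is a theorem of Kleinbock and Rao \cite{KR}. The lower bound in the second was anticipated, with one logarithm fewer, in \cite[Remark 6]{KSY}. See \cite{Si} for the analogous problem on badly approximable matrices.

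Beresnevich, Guan, Marnat, Ram\'irez and Velani \cite{BGMRV} proved that there are Dirichlet improvable vectors which are neither badly approximable nor singular, and asked for the dimension of the set of such vectors. We answer this question for all matrices.

\begin{thm}\label{folk}
For the supremum norms, the Dirichlet improvable matrices which are neither badly approximable nor singular form a set of dimension $mn$.
\end{thm}

These statements are deduced from two results about the flow. Put $\chi=\frac1m+\frac1n$, so that $a_tu_Aa_{-t}=u_{e^{\chi t}A}$. For an invariant probability measure $\nu$ let $h(\nu)$ be the entropy of $a_1$, and write $\dim\nu:=h(\nu)/\chi$. We call $\nu$ \emph{large} if it is an ergodic $\{a_t\}$-invariant probability measure on $X$ with $h(\nu)>d-1$, that is, with $\dim\nu>D_0$. Let $\cG(\nu)$ be the set of $A\in M$ such that, as $T\to\infty$,
$$\frac1T\int_0^T\delta_{a_t\Lambda_A}\,dt\to\nu\qquad\text{and}\qquad\dist(a_T\Lambda_A,\supp\nu)\to0 .$$

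\begin{thm}\label{generic}
If $\nu$ is large, then $\dim(\cG(\nu)\cap O)=\dim\nu$ for every nonempty open $O\subset M$.
\end{thm}

This resembles Bowen's theorem on the entropy of the set of generic points \cite{Bo}. The difference is that our points must lie on the single unstable leaf $\{\Lambda_A\}$. Since $a_t$ has a large centralizer $Z$, a shadowing argument only produces orbits which follow $z\supp\nu$ for some uncontrolled $z\in Z$, and it is not even clear that $\cG(\nu)$ is nonempty.

Let $\oX=X\cup\{\infty\}$ be the one-point compactification. For a continuous $f:\oX\to\R$ put $f^*(A)=\limsup_{t\to\infty}f(a_t\Lambda_A)$ and $D_f(c)=\dim\{f^*\le c\}$.

\begin{thm}\label{general}
Suppose that $c<\max f$ and $D_f(c)>D_0$. Then for every nonempty open $O\subset M$,
$$\dim\{A\in O:f^*(A)=c\}=D_f(c)=\max\{\dim\nu:\nu\text{ is large and }f\le c\text{ on }\supp\nu\}.$$
Moreover $D_f(c')>D_f(c)$ for all $c'>c$, and $D_f$ is right continuous at $c$.
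\end{thm}

\begin{rmk}
For $f=\ell^d$ this is a variational formula for $D(c)$. We obtain no closed formula. We also do not prove that $D$ is left continuous on $(0,\theta)$, which would be an analogue of Moreira's theorem \cite{Mo} on the classical Lagrange spectrum.
\end{rmk}

The proof goes as follows. In \S\ref{sec:entropy} we show that $D_f(c)$, once it exceeds $D_0$, is at most the dimension of an invariant measure carried by $\{f\le c\}$. In \S\ref{sec:cusp} we construct large measures arbitrarily far out in the cusp. The main step is \S\ref{sec:steer}. When an orbit jumps between nearby points of $\supp\nu$, its position along $Z$ changes by a small commutator. For large $\nu$ these commutators generate $Z$, so the unwanted element $z$ can be steered to the identity. The use of such commutators is inspired by Brin's work on frame flows \cite{Br} and by the high entropy method of Einsiedler and Katok \cite{EK}. In \S\ref{sec:level} we reach the exact value $c$ by applying the intermediate value theorem to $z\mapsto\sup_{z\supp\nu}f$. Theorems \ref{top} and \ref{folk} are proved in \S\ref{sec:top}.

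\section{Entropy and dimension}\label{sec:entropy}

\subsection{Coordinates and known results}
Let $G=\SL_d(\R)$. Let $Z$ be the identity component of the centralizer of $\{a_t\}$, which consists of block diagonal matrices, and put $v_B=\left(\begin{smallmatrix}I_m&0\\B&I_n\end{smallmatrix}\right)$ for $B\in M_{n,m}(\R)$. We write $|A|$ for the largest absolute value of an entry of $A$, and $B(A,R)$ for closed balls in this norm. Fix a right invariant Riemannian metric on $G$, scaled so that $\dist(u_A,e)\le|A|$ and $\dist(v_B,e)\le|B|$. Let $G_\e$ be the open $\e$-ball about $e$. Then $G_\e x$ is the open $\e$-ball about $x\in X$.

There are $\e_0>0$ and $C_0\ge2$ such that for $\e\le\e_0$ every $g\in G_{2\e}$ factors smoothly as
\begin{equation}\label{factor}
g=u_{-A}\,z\,v_B,\qquad z\in Z,\qquad |A|+\dist(z,e)+|B|<C_0\e .
\end{equation}
After decreasing $\e_0$ we get the following shadowing statement.

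\begin{lem}\label{shadow}
Let $\e\le\e_0$ and $x\in G_\e y$. There is a map $A\mapsto A^*$ from $B(0,\e)$ to $B(0,C_0\e)$ such that $|A_1^*-A_2^*|\ge\frac12|A_1-A_2|$ and $\dist(a_tu_{A^*}x,a_tu_Ay)<C_0\e$ for all $t\ge0$.
\end{lem}

\begin{proof}
Write $x=gy$ with $g\in G_\e$, and factor $gu_{-A}=u_{-A^*}zv_B$. Then $a_tu_{A^*}x=zv_{e^{-\chi t}B}\,a_tu_Ay$. Finally, $A^*$ is a smooth function of $(g,A)$ which equals $A$ when $g=e$.
\end{proof}

We use three known results throughout. The first holds because the conditional measures of $\nu$ on stable and on unstable leaves have exact dimension $h(\nu)/\chi$; see \cite{LY} and \cite[\S7]{EL}.

\begin{thmLY}
Let $\nu$ be an ergodic invariant probability measure on $X$ and $E$ a Borel set with $\nu(E)>0$. Then $\dim\{A:u_Ax\in E\}\ge\dim\nu$ for some $x\in E$. The same holds with $v_B$ in place of $u_A$.
\end{thmLY}

The second is \cite[Theorem 1.5 and Remark 1.6]{KKLM}, in our time normalization.

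\begin{thmKKLM}
For every $\e>0$ there are $\tau\in\N$, a compact $Q_0\subset X$ and a locally bounded function $C$ on $X$ with the following property. For $x\in X$, $N\in\N$ and $0<\beta\le1$, the set of $A\in B(0,1)$ such that $a_{j\tau}u_Ax\notin Q_0$ for at least $\beta N$ values of $j\in\{1,\dots,N\}$ can be covered by $C(x)e^{(d-\beta+\e)\tau N}$ balls of radius $e^{-\chi\tau N}$.
\end{thmKKLM}

In particular, for a compact $Q\subset X$ and $L\in\N$ there is $C=C(\e,Q,L)$ such that for all $x\in Q$ and $T\in\N$,
\begin{equation}\label{cuspcover}
\begin{gathered}
\{A\in B(0,1):a_ju_Ax\notin Q_0\text{ for all integers }L\le j<T\}\\
\text{can be covered by }Ce^{(d-1+\e)T}\text{ balls of radius }e^{-\chi T}.
\end{gathered}
\end{equation}

The third is the \emph{equidistribution of horospheres} \cite[\S2.2]{KM}. Let $\{h_t\}$ be a nontrivial diagonal one-parameter subgroup of $\SL_k(\R)$, $k\ge2$, and let $V$ be a nonempty bounded open subset of its expanding horospherical subgroup. Then $h_tVx$ equidistributes in $\SL_k(\R)/\SL_k(\Z)$ as $t\to\infty$, uniformly for $x$ in compact sets.

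\subsection{Cantor sets}
A \emph{move} at $x\in X$ is a pair $(A,t)\in M\times[1,\infty)$. Its \emph{duration} is $t$, its \emph{endpoint} is $a_tu_Ax$, and its \emph{trace} is $\{a_su_Ax:0\le s\le t\}$. If $(A',t')$ is a move at the endpoint, the \emph{composition} of the two moves is $(A+e^{-\chi t}A',t+t')$. Its trace consists of the first trace, displaced by at most $|A'|$, followed by the second.

Given $R>0$, the \emph{ball} of the move is $B(A,Re^{-\chi t})$. If $\tilde A$ lies in this ball, the orbit of $u_{\tilde A}x$ follows the trace within distance $R$ up to time $t$. A finite family of moves $(A_i,t_i)$ at $x$ is \emph{$(R,s)$-admissible} if their balls are pairwise disjoint, lie in $B(0,R)$, and $\sum_ie^{-\chi st_i}\ge1$.

\begin{lem}\label{tree}
Let $Y_0,Y_1,\ldots\subset X$ and $T_k=o(k)$. Suppose that at each $x\in Y_k$ we are given an $(R,s)$-admissible family of moves with durations at most $T_k$ and endpoints in $Y_{k+1}$. Then for $x\in Y_0$, the matrices obtained as limits of infinite compositions of these moves, starting at $x$, form a set of dimension at least $s$.
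\end{lem}

\begin{proof}
At each step, choose a move with probability proportional to $e^{-\chi st_i}$. This defines a measure on the limit set for which the ball of a composition of duration $t$ has mass at most $e^{-\chi st}$. Given a large $\tau$, stop every composition as soon as its duration is at least $\tau$. This takes at most $\tau+1$ steps, so the duration is then $\tau+o(\tau)$. The balls of the stopped compositions are disjoint, so a ball of radius $e^{-\chi\tau}$ meets at most $e^{o(\tau)}$ of them. Its mass is therefore at most $e^{-\chi s\tau+o(\tau)}$, and the mass distribution principle applies.
\end{proof}

Two remarks will be used with this lemma. If $A$ is the limit of the moves $(A_k,t_k)$, then during the $k$th move the orbit of $u_Ax$ follows the trace of that move within distance $R$, and also within distance $O(\sup_{j>k}|A_j|)$. Next, suppose that $Y_0$ is open and nonempty, and let $O\subset M$ be open and nonempty. By equidistribution there is a move at $\Z^d$ with ball in $O$ and endpoint in $Y_0$. Starting with this move, we obtain orbits $\{a_t\Lambda_A\}$ with $A\in O$. The same works for any lattice in place of $\Z^d$.

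\subsection{From dimension to entropy}
The flow extends continuously to $\oX$, fixing $\infty$. The next proof adds the covering estimate \eqref{cuspcover} to Misiurewicz's proof of the variational principle, in the spirit of \cite[Theorem 1.3]{KKLM}.

\begin{prop}\label{entropy}
Let $T_k\to\infty$ be integers. Let $\sigma_k$ be probability measures on $B(0,1)$ giving mass at most $e^{-\chi(s-o(1))T_k}$ to every ball of radius $e^{-\chi T_k}$. Suppose that
\begin{equation}\label{averages}
\frac1{T_k}\int_0^{T_k}\!\!\int\delta_{a_t\Lambda_A}\,d\sigma_k(A)\,dt
\end{equation}
converges to a measure $\bar\nu$ on $\oX$. Then
$$\chi s\le h(\bar\nu)+(d-1)\bar\nu(\{\infty\}).$$
If $s>D_0$, there is a large measure $\nu$ with $\dim\nu\ge s$ and $\supp\nu\subset\supp\bar\nu$.
\end{prop}

\begin{proof}
The last assertion follows from the inequality by ergodic decomposition, since the right hand side equals $d-1$ for $\delta_\infty$. Passing to a subsequence, we may assume that the averages over the integer times $0\le j<T_k$ converge to an $a_1$-invariant measure $\nu'$. Then $\bar\nu=\int_0^1a_t\nu'\,dt$, so $\nu'$ and $\bar\nu$ have the same entropy and the same mass at $\infty$.

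Fix $\e>0$ and take $Q_0$ from Theorem KKLM. Choose a compact $Q\supset Q_0$ which contains all $\Lambda_A$ and satisfies $\nu'(\oX\ssm\operatorname{int}Q)<\nu'(\{\infty\})+\e$. Choose $\eta_1\le1$ such that $A\mapsto u_Ax$ is injective on $B(0,\eta_1)$ for $x\in Q$. By \eqref{cuspcover}, if $L$ is large then for all $l\ge L$ and $x\in Q$,
\begin{equation}\label{cut}
\begin{gathered}
\{A\in B(0,1):a_ju_Ax\notin Q\text{ for }1\le j\le l\}\\
\text{can be cut into }e^{(d-1+2\e)l}\text{ sets of diameter at most }\eta_1e^{-\chi(l+1)}.
\end{gathered}
\end{equation}
We also take $L$ so large that, for large $T$, there are at most $e^{\e T}$ families of disjoint integer intervals of length at least $L$ in $[0,T)$.

Let $Q'\supset\bigcup_{0\le j\le L}a_jQ$ be compact with $\nu'$-null boundary. Choose $\eta\le\eta_1$ such that $A\mapsto u_Ax$ is injective on $B(0,e^\chi\eta)$ for $x\in Q'$. Let $\mathcal P$ be a finite partition of $\oX$, with $\nu'$-null boundaries, into $\oX\ssm Q'$ and small subsets of $Q'$. By compactness we can make these subsets so small that, whenever $x$ and $u_Ax$ lie in the same one,
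\begin{equation}\label{fine}
|A|\le e^\chi\eta\quad\text{or}\quad\big(x\in Q\text{ and }|A|\le\eta_1\big)\qquad\Longrightarrow\qquad|A|\le\eta .
\end{equation}

Put $T=T_k$. A \emph{long excursion} of $A$ is a maximal interval of integers $j\in[0,T)$ with $a_j\Lambda_A\notin Q$ whose length is at least $L$. At all other integer times in $[0,T)$ we have $a_j\Lambda_A\in Q'$. Let $\mathcal P_T$ be the partition of $B(0,1)$ by the $\mathcal P$-itinerary of $\Lambda_A$ at the times $0\le j<T$. Let $\mathcal E$ be its refinement by the family of long excursions.

Consider an atom $E$ of $\mathcal E$ whose long excursions have total length $l(E)$. We cut $E$ into pieces inductively, so that at each time $j$ outside the long excursions the pieces have diameter at most $\eta e^{-\chi j}$. At $j=0$ this takes $O_\eta(1)$ pieces. If both $j$ and $j+1$ lie outside the long excursions, no further cutting is needed, by \eqref{fine}. If a long excursion of length $l$ starts at $j+1$, then $a_j\Lambda_A\in Q$ on $E$, and we cut each piece according to \eqref{cut}. Either $j+l+1=T$, or the orbits are back in $Q$ at time $j+l+1$ and \eqref{fine} restores the inductive hypothesis. In the end every piece has diameter $O(e^{-\chi T})$, so
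$$\sigma_k(E)\ll_\eta e^{(d-1+2\e)l(E)}e^{-\chi(s-o(1))T}.$$
Taking logarithms and averaging over $E$ gives
$$\chi(s-o(1))T\le H_{\sigma_k}(\mathcal P_T)+\e T+(d-1+2\e)\sum_E\sigma_k(E)l(E).$$
For large $k$ the last sum is at most $(\nu'(\{\infty\})+\e)T$. By Misiurewicz's argument \cite[proof of Theorem 8.6]{Wa}, $\limsup T_k^{-1}H_{\sigma_k}(\mathcal P_{T_k})\le h(\nu')$. It remains to let $\e\to0$.
\end{proof}

Let $\omega(A)\subset\oX$ be the set of limit points of $a_t\Lambda_A$ as $t\to\infty$.

\begin{cor}\label{varcor}
Let $F_1\supset F_2\supset\cdots$ be closed subsets of $\oX$ and let $s>D_0$. If $\dim\{A:\omega(A)\subset F_k\}\ge s$ for all $k$, then $\bigcap_kF_k$ carries a large measure $\nu$ with $\dim\nu\ge s$.
\end{cor}

\begin{proof}
The set $\{A:\omega(A)\subset F_k\}$ is Borel and invariant under integer translations. By Frostman's lemma its intersection with $B(0,1)$ carries a probability measure $\sigma_k$ with $\sigma_k(B(A,R))\ll_kR^{s-1/k}$. If $T_k$ grows fast enough, the mass condition of Proposition \ref{entropy} holds and every limit of \eqref{averages} is carried by $\bigcap_kF_k$.
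\end{proof}

\section{Large measures near the cusp}\label{sec:cusp}

In this section we show that the hypothesis of Theorem \ref{general} holds for $f=\ell^d$ and every $c>0$. For vectors, the inequality $D(c)>D_0$ is due to Cheung and Chevallier \cite{CC}. Like them, we keep track of a short vector and of the quotient lattice.

\begin{prop}\label{cusp}
For every $c>0$ there is a large measure whose support is a compact subset of $\{\Lambda\in X:\ell(\Lambda)^d\le c\}$.
\end{prop}

\begin{proof}
In this proof lengths of vectors are Euclidean. Fix $0<\rho<1$, and let $\mathcal Y\subset X$ be the set of lattices with a primitive vector $w\in\{0\}\times\R^n$ of length $\rho$. Let $\Lambda\in\mathcal Y$. After applying an orthogonal map of $\R^n$ we may assume that $w=\rho e_d$. For large $T$ consider the matrices
$$A=\begin{pmatrix}A'&\alpha\mathbf b\\ \mathbf c^{\mathsf T}&\alpha\end{pmatrix},\qquad\alpha=\beta e^{-T/m},\quad 1\le\beta\le2,$$
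where $A'\in M_{m-1,n-1}(\R)$, $\mathbf b\in\R^{m-1}$ and $\mathbf c\in\R^{n-1}$ have entries in $(0,1)$. The lattice $\Lambda_T=a_Tu_A\Lambda$ contains the primitive vector $w_T=\rho(\beta\mathbf b,\beta,0,e^{-T/n})$. This vector spans the kernel of the map
$$\pi:\R^{m-1}\times\R\times\R^{n-1}\times\R\to\R^{d-1},\qquad\pi(\xi,\xi',\eta,\eta')=(\xi-\xi'\mathbf b,\ \eta'-\beta^{-1}e^{-T/n}\xi',\ \eta).$$
Let $\bar\Lambda\subset\R^{d-1}$ be the lattice of covolume $1/\rho$ obtained from $\Lambda$ by forgetting the last coordinate. A direct computation gives
\begin{equation}\label{quotient}
\pi(\Lambda_T)=\diag(I_{m-1},-\beta^{-1},I_{n-1})\,h_TN\bar\Lambda,
\end{equation}
where
$$h_T=\diag\big(e^{T/m}I_{m-1},\,e^{T/m-T/n},\,e^{-T/n}I_{n-1}\big),\qquad N=\begin{pmatrix}I_{m-1}&-\mathbf b&A'-\mathbf b\mathbf c^{\mathsf T}\\0&1&\mathbf c^{\mathsf T}\\0&0&I_{n-1}\end{pmatrix}.$$
Since $d\ge3$, $\{h_T\}$ is a nontrivial subgroup of $\SL_{d-1}(\R)$. The map $(A',\mathbf b,\mathbf c)\mapsto N$ preserves volume, and its image is an open subset of the expanding horospherical subgroup of $\{h_T\}$.

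Fix a nonempty bounded open set $\mathcal V$ of lattices of covolume $1/\rho$ in $\R^{d-1}$, each having a primitive vector within $\rho/10$ of $\rho e_m$. Call $A$ \emph{good} if $h_TN\bar\Lambda\in\mathcal V$. We have $dA=e^{-T}\beta^{m-1}\,d\beta\,dA'\,d\mathbf b\,d\mathbf c$. Hence, by equidistribution, there is $\kappa=\kappa(\rho)>0$ such that the good matrices have measure at least $\kappa e^{-T}$ for all large $T$, uniformly for $\Lambda$ in a bounded subset of $\mathcal Y$.

Let $A$ be good. By \eqref{quotient} and Mahler's criterion, $\Lambda_T$ lies in a compact set depending only on $\rho$. Lift the distinguished primitive vector of $\pi(\Lambda_T)$ to $\Lambda_T$, and subtract a multiple of $w_T$ so that the $m$th coordinate is at most $\rho$ in absolute value. The result is a primitive vector $w'$ of length $O(\rho)$ whose last coordinate has absolute value $\asymp\rho$. So there are $A''=O(1)$ and $\tau=O(1)$ such that $a_\tau u_{A''}w'$ lies in $\{0\}\times\R^n$ and has length $\rho$. The move
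\begin{equation}\label{cuspmove}
(A+e^{-\chi T}A'',\ T+\tau)
\end{equation}
at $\Lambda$ therefore ends in a bounded set $Y\subset\mathcal Y$ which depends only on $\rho$. We may assume that $Y$ is invariant under orthogonal maps of $\R^n$ and contains $a_{t_0}\Z^d$, where $e^{-t_0/n}=\rho$.

Now let $\Lambda\in Y$. Fix a large constant $R=R(m,n)$, so that the balls of the moves \eqref{cuspmove} lie in $B(0,R)$. Take a maximal $Ce^{-\chi T}$-separated set of good matrices, with $C=C(m,n)$ large. Since $\chi mn=d$, this gives $\gg\kappa e^{(d-1)T}$ moves with disjoint balls. If $\tilde A$ lies in one of these balls, its last column has length $\asymp e^{-T/m}$, because $\chi>1/m$. This has two consequences. First,
\begin{equation}\label{short}
a_tu_{\tilde A}w\ \text{ has length }\ O\big(\rho(e^{(t-T)/m}+e^{-t/n})\big)=O(\rho)\qquad\text{for }0\le t\le T+\tau .
\end{equation}
Second, if $T$ runs through the multiples of a large constant, then balls belonging to different values of $T$ are disjoint.

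Each such $T$ contributes $\gg\kappa$ to $\sum_ie^{-(d-1)t_i}$, where $t_i$ are the durations. A fixed finite set of values of $T$ makes this sum at least $2$ for all $\Lambda\in Y$. The resulting families are $(R,s)$-admissible for some $s>D_0$ independent of $\Lambda$. Apply Lemma \ref{tree} with $Y_k=Y$, starting from $a_{t_0}\Z^d$. The durations are bounded, so by \eqref{short} the orbits we obtain stay in a fixed compact subset of $X$ on which $\ell\ll\rho$. For small $\rho$, Corollary \ref{varcor} completes the proof.
\end{proof}

\section{Steering along the centralizer}\label{sec:steer}

In this section $\nu$ is a large measure and $S\subset X$ is its support. Our goal is the following specification property.

\begin{prop}\label{glue}
For every $\eta>0$ there are $\delta_\eta>0$ and a neighborhood $\Omega$ of $e$ in $Z$ with the following property. Let $Q\subset S$ be compact, $0<\delta\le\delta_\eta$, $y\in S$, $y_*\in\Omega S$ and $\e>0$. Then there is $T_0$ such that at every $x\in G_\delta Q$ there is a move $(A,t)$, with $|A|<C_0\delta$ and $t\le T_0$, whose endpoint lies in $G_\e y$ and whose trace lies in $G_{2\eta}S$ and meets $G_\e y_*$.
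\end{prop}

The point is that the final accuracy $\e$ does not depend on the initial accuracy $\delta$.

\subsection{Tangent directions}
Let $S'$ be the set of $x\in S$ such that $\{a_tx:t\ge t_0\}$ is dense in $S$ for every $t_0$. It is an invariant Borel set of full measure, and so it is dense in $S$. For $x\in S'$ let $\cT(x)$ be the set of limit points of $A/|A|$ as $A\to0$ through nonzero matrices with $u_Ax\in S'$. This closed subset of the unit sphere is determined by countably many analytic conditions on $x$, so it depends measurably on $x$. It is constant along orbits, because $a_t$ acts on $M$ by scalars. By ergodicity it is almost everywhere equal to a fixed set $\cT$.

Put $\cT_+=\cT\cap(-\cT)$, and let $V_+\subset M$ be its linear span. Define $\cT_-$ and $V_-\subset M_{n,m}(\R)$ in the same way, using $v_B$ in place of $u_A$.

\begin{lem}\label{tangent}
The spaces $V_+$ and $V_-$ have dimension at least $\dim\nu$. In particular their codimensions are less than $mn/d$.
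\end{lem}

\begin{proof}
Let $p$ be a linear projection of $M$ onto $V_+$. By compactness, $\cT$ has a neighborhood $W$ in the unit sphere such that $|p(A)|>\frac12$ on $W\cap(-W)$. There are $\e>0$ and a Borel set $E\subset S'$ of positive measure such that $A/|A|\in W$ whenever $x\in E$, $u_Ax\in S'$ and $0<|A|<\e$.

Suppose that $u_{A_1}x$ and $u_{A_2}x$ lie in $E$, with $0<|A_1-A_2|<\e$. Applying the last property at both points, we see that the direction of $A_1-A_2$ lies in $W\cap(-W)$. Hence for every $x$ the map $p$ is locally bi-Lipschitz on $\{A:u_Ax\in E\}$, and this set has dimension at most $\dim V_+$. Now apply Theorem LY. The proof for $V_-$ is the same.
\end{proof}

\begin{lem}\label{algebra}
The Lie algebra $\mathfrak z$ of $Z$ is generated by $\diag(\frac1mI_m,-\frac1nI_n)$ and the matrices $\diag(AB,-BA)$ with $A\in V_+$ and $B\in V_-$.
\end{lem}

\begin{proof}
By symmetry we may assume that $m\ge n$, so that $m\ge2$. Let $k$ be the larger of the codimensions of $V_+$ and $V_-$. Since $k<mn/d$, we have $k<n$ and $2k<m$. Let $\mathfrak l$ be the subalgebra generated by the given matrices, and let $\mathcal N$ be its orthogonal complement in $\mathfrak z$ for the trace form. We must show that $\mathcal N=0$.

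Let $\diag(P,P')\in\mathcal N$. Then $P$ and $P'$ are traceless, and the map $\Phi(A)=PA-AP'$ sends $V_+$ into the annihilator $W\subset M$ of $V_-$. As $\dim W\le k$, we get $\rank\Phi\le2k$. If $P'\ne0$, there is $y\in\R^n$ with $y$ and $P'y$ linearly independent. Then $A\mapsto\Phi(A)y$ maps $M$ onto $\R^m$, which contradicts $2k<m$. So $P'=0$, and $n\rank P=\rank\Phi<2n$.

Thus $\mathcal N$ is a linear subspace of $\mathfrak{sl}_m$ consisting of matrices of rank at most one. Suppose that $\mathcal N\ne0$. Its nonzero elements then have a common image or a common kernel, and we claim that $\dim\mathcal N\le k$ in both cases.

In the first case $\mathcal N=\{v\phi:\phi\in\Psi\}$, with $v$ a column and $\Psi$ a space of rows. The rows $\phi A$, for $\phi\in\Psi$ and $A\in V_+$, span a space of dimension at most $\dim W<n$, so they all vanish on some $y\ne0$. The equations $\phi Ay=0$ are $\dim\Psi$ independent linear conditions satisfied on $V_+$, whence $\dim\Psi\le k$. In the second case $\mathcal N=\{v\phi:v\in\Psi\}$, with $\phi$ a row and $\Psi$ a space of columns. Since $k<n$, some $A\in V_+$ has $\phi A\ne0$. Then $v\mapsto v\phi A$ embeds $\Psi$ in $W$, and the claim follows.

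Finally, $[\mathfrak l,\mathcal N]\subset\mathcal N$, and $\mathfrak l\cap\mathfrak{sl}_m$ has codimension $\dim\mathcal N$ in $\mathfrak{sl}_m$. So for $0\ne P\in\mathcal N$ we have $\dim[\mathfrak{sl}_m,P]\le2\dim\mathcal N<m$. But the conjugacy class of a nilpotent matrix of rank one has dimension $2m-2\ge m$. This is a contradiction.
\end{proof}

\subsection{The specification property}

\begin{proof}[Proof of Proposition \ref{glue}]
Write $x\rightsquigarrow y$ if for every $\e>0$ there is a move $(A,t)$ at $x$ with $|A|<\e$, endpoint in $G_\e y$ and trace in $G_{\eta+\e}S$. For fixed $x$, the set of such $y$ is closed. The relation is transitive: a move with these properties at $y$ has the same properties at all points near $y$, so it can be composed with a sufficiently accurate move from $x$ to $y$. The trace of the composition passes close to $y$.

Let $\Omega$ be the connected component of $e$ in $Z\cap G_{\eta/2}$. For $z,z'\in\Omega$ write $z\prec z'$ if $zx\rightsquigarrow z'y$ for all $x\in S'$ and $y\in S$. This relation is also transitive, and closed in $z'$. We claim that
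\begin{equation}\label{control}
z\prec z'\qquad\text{for all }z,z'\in\Omega .
\end{equation}
Moves with $A=0$ show that $z\prec za_s$ whenever both elements lie in $\Omega$.

Fix $x_0\in S'$ at which both sets of tangent directions take their almost sure values. Let $A$ and $B$ be small matrices such that $x_+=u_Ax_0$ and $x_-=v_Bx_0$ lie in $S'$. Put
$$A'=A(I_n-BA)^{-1},\qquad B'=(I_n-BA)^{-1}B,\qquad\zeta=\diag\big((I_m-AB)^{-1},\,I_n-BA\big).$$
Multiplying out gives $u_{A'}v_Bu_{-A}=\zeta v_{B'}$, and therefore
\begin{equation}\label{jump}
u_{A'}x_-=\zeta v_{B'}x_+ .
\end{equation}
We show that $z\prec z\zeta$, provided that $z,z\zeta\in\Omega$ and that $A$ and $B$ are small in terms of $\eta$.

Let $x\in S'$ and $y\in S$. Choose a large $t'$ with $a_{t'}x_+$ close to $y$, so that $a_{t'}\zeta v_{B'}x_+$ is close to $\zeta y$. Then choose a large $t$ with $a_tx$ close to $x_-$, the accuracy depending on $t'$, and put $u=u_{e^{-\chi t}A'}$. Up to time $t$ the orbit of $ux$ stays within $|A'|$ of $S$. By \eqref{jump} it then follows the orbit of $\zeta v_{B'}x_+$ for time $t'$, staying within $O(|A|+|B|)$ of $S$, and ends as close to $\zeta y$ as we wish. Now multiply this orbit by $z$. We have $zux=(zuz^{-1})zx$, and $zuz^{-1}=u_{A''}$ with $A''\to0$ as $t\to\infty$. Hence $zx\rightsquigarrow z\zeta y$, as required.

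Next let $A\in\cT_+$, $B\in\cT_-$ and $Y=\diag(AB,-BA)$. Choose sequences $A_j,B_j\to0$ realizing these directions at $x_0$, and put $\e_j=|A_j||B_j|$. The corresponding elements are $\zeta_j=\exp(\e_j(Y+o(1)))$. So $\zeta_j^{\lfloor s/\e_j\rfloor}\to\exp(sY)$, uniformly for bounded $s\ge0$. By transitivity and closedness, $z\prec z\exp(sY)$ whenever $z\exp([0,s]Y)\subset\Omega$. The same holds for $-Y$, because $\cT_+=-\cT_+$. We can thus travel inside $\Omega$, in both directions, along a family of left invariant vector fields. By Lemma \ref{algebra} this family is bracket generating, and the Chow--Rashevskii theorem gives \eqref{control}.

To finish, we may replace $y_*$ by a nearby point of $\Omega S'$. Let $x$ lie in the closure of $G_\delta Q$, and pick $x'\in S'$ with $x\in G_{2\delta}x'$. By \eqref{factor} we have $u_Ax=zv_Bx'$ with $|A|+\dist(z,e)+|B|<C_0\delta$. If $\delta_\eta$ is small, then $z\in\Omega$ and the forward orbit of $u_Ax$ lies in $G_\eta S$. This orbit accumulates at $zx'$. Hence, by \eqref{control},
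$$u_Ax\rightsquigarrow zx'\rightsquigarrow y_*\rightsquigarrow y .$$
This yields a move at $x$ with all the required properties except the bound on the duration. The same move works on a neighborhood of $x$, and compactness provides $T_0$.
\end{proof}

\subsection{Translates of the support}

\begin{lem}\label{dense}
The set $ZS$ is dense in $X$.
\end{lem}

\begin{proof}
The group $Z'=\SL_m(\R)\times\SL_n(\R)\subset Z$ is generated by unipotent one-parameter subgroups. By Ratner's theorem \cite{Ra}, for $x=g\Z^d$ we have $\overline{Z'x}=F_xx$ with $F_x\supset Z'$ a closed connected subgroup. Moreover $g^{-1}F_xg$ belongs to a fixed countable family $\mathcal H$ of connected subgroups with closed orbits through $\Z^d$ \cite[Proposition 2.1]{DM}. It is the smallest member of $\mathcal H$ containing $g^{-1}Z'g$, so the Lie algebra $\mathfrak f_x$ of $F_x$ is a Borel function of $x$. We show that $F_x=G$ for $\nu$-almost every $x$.

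We have $\mathfrak f_{a_tx}=\operatorname{Ad}(a_t)\mathfrak f_x$, and a recurrent point of $\operatorname{Ad}(a_t)$ in a Grassmannian is fixed. By Poincar\'e recurrence, $\mathfrak f_x$ is almost surely the sum of its intersections with $\mathfrak z$ and with the Lie algebras of $\{u_A\}$ and $\{v_B\}$. These last two algebras are irreducible under $Z'$, and together they generate $\mathfrak{sl}_d$. So if $F_x\ne G$, then $F_x$ preserves $\{0\}\times\R^n$ or $\R^m\times\{0\}$.

Suppose that it preserves $\{0\}\times\R^n$. The group $Z'$ has only two proper nonzero invariant subspaces, so $g^{-1}F_xg\in\mathcal H$ has at most two. Thus $g^{-1}(\{0\}\times\R^n)$ belongs to a fixed countable set of subspaces. The map $A\mapsto(u_Ag)^{-1}(\{0\}\times\R^n)$ is injective, so the set of such $x$ meets each orbit of $\{u_A\}$ in a countable set. It is null by Theorem LY. The other case is treated in the same way using $v_B$.
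\end{proof}

\section{The dimension of the level sets}\label{sec:level}

We begin with generic points.

\begin{proof}[Proof of Theorem \ref{generic}]
If $\dim\cG(\nu)>s$, then $\cG(\nu)\cap B(0,1)$ carries a Frostman measure $\sigma$ of exponent $s$. With $\sigma_k=\sigma$ the averages \eqref{averages} converge to $\nu$, and Proposition \ref{entropy} gives $s\le\dim\nu$. This is the upper bound.

For the lower bound fix $0<s<s'<\dim\nu$ and put $S=\supp\nu$. By the theorems of Birkhoff and Egorov, there is a compact $E\subset S$ of positive measure on which the orbit averages converge to $\nu$ uniformly. Let $Q$ be the intersection of $S$ with a closed ball centered on $S$. By uniformity, the orbit of any point of $E$ visits $Q$ during $[T,T+o(T)]$, with $o(T)$ independent of the point. By Theorem LY there is $y\in E$ such that
$$E_\e=\{A\in B(0,\e):u_Ay\in E\}$$
has dimension greater than $s'$ for every $\e>0$. Hence for all large $T$, depending on $\e$, the set $E_\e$ contains an $e^{-\chi T}$-separated set with at least $e^{\chi s'T}$ elements.

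Put $R=1/10$. Choose $\e_j\downarrow0$ with $\e_1\le\e_0$, $4C_0^2\e_1\le R$ and $C_0\e_j\le\delta_{1/j}$. Let $T_0(j)$ be given by Proposition \ref{glue} for $\eta=1/j$, $\delta=C_0\e_j$, $y_*=y$ and $\e=\e_{j+1}$. Let $T=T(j)\ge jT_0(j)$ be large, and take a separated subset of $E_{\e_j}$ as above.

Let $x\in G_{\e_j}y$. For each $A$ in the separated set choose $t\in[T,T+o(T)]$ with $a_tu_Ay\in Q$. By Lemma \ref{shadow} the move $(A^*,t)$ at $x$ ends in $G_{C_0\e_j}Q$. Compose it with the move from Proposition \ref{glue}. The composition ends in $G_{\e_{j+1}}y$, and its ball lies in $B(A^*,2Re^{-\chi T})\subset B(0,R)$. These balls are disjoint, because the matrices $A^*$ are $\frac12e^{-\chi T}$-separated. There are at least $e^{\chi s'T}$ of them, and the durations are at most $T+o(T)+T_0(j)$. So the family is $(R,s)$-admissible once $T(j)$ is large enough.

Let $j(k)$ tend to infinity, with increments $0$ or $1$, so slowly that $T(j(k))=o(k)$. Lemma \ref{tree}, with $Y_k=G_{\e_{j(k)}}y$, gives a subset of $O$ of dimension at least $s$. Let $A$ belong to it. During the $k$th move the orbit of $\Lambda_A$ is within $o(1)$ of $S$. For all but a proportion $o(1)$ of that move, it is within $o(1)$ of a long orbit segment starting in $E$. Since the $k$th move has duration $o(k)$, it follows that $A\in\cG(\nu)$.
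\end{proof}

To prove strict monotonicity we let orbits make short detours away from $S$. The freedom to choose the times of the detours increases the dimension.

\begin{prop}\label{strict}
Let $\nu$ be a large measure with support $S\ne X$, and let $\eta>0$. Then the set of $A$ such that $a_t\Lambda_A\in G_{3\eta}S$ for all large $t$ has dimension greater than $\dim\nu$.
\end{prop}

\begin{proof}
Put $h=h(\nu)$, and take $Q_0$ from Theorem KKLM for some $\e_1<h-(d-1)$. Enlarge $Q_0$ so that $Q=Q_0\cap S$ has positive measure. For $T\in\N$ let $N_T$ be the largest cardinality of an $e^{-\chi T}$-separated subset of any of the sets
\begin{equation}\label{returns}
\{A\in B(0,1):u_Ax\in S,\ a_Tu_Ax\in Q\},\qquad x\in Q.
\end{equation}
We first show that
\begin{equation}\label{diverge}
\sum_TN_Te^{-hT}=\infty .
\end{equation}

Suppose not, and choose $L$ with $\sum_{T\ge L}N_Te^{-hT}<1$. Define $N_T'\le N_T$ in the same way, adding to \eqref{returns} the condition that $a_ju_Ax\notin Q$ for all integers $L\le j<T$. By \eqref{cuspcover}, the sequence $N_T'e^{-(d-1+\e_1)T}$ is bounded. Hence $\gamma:=\sum_{T\ge L}N_T'e^{-\chi sT}<1$ for some $s<\dim\nu$.

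Let $S''$ be the set of points of $S$ which visit $Q$ at infinitely many positive integer times. For $x\in Q$ put $E(x)=\{A\in B(0,1):u_Ax\in S''\}$. Sort the elements of $E(x)$ by their first visit to $Q$ at an integer time $T\ge L$, and take a maximal separated subset of each class. This covers $E(x)$ by balls $B(A_i,e^{-\chi T_i})$ with $\sum_ie^{-\chi sT_i}\le\gamma$ and $x_i=a_{T_i}u_{A_i}x\in Q$. The part of $E(x)$ in the $i$th ball is $A_i+e^{-\chi T_i}E(x_i)$. Iterating, we get $\dim E(x)\le s$ for all $x\in Q$. This contradicts Theorem LY for the set $S''\cap Q$, and proves \eqref{diverge}.

Take $\delta_\eta$ and $\Omega$ from Proposition \ref{glue}. Since $\Omega$ generates $Z$ and $S\ne X$, Lemma \ref{dense} gives a point $y_*\in\Omega S\ssm S$. Choose $R\le\min(\eta,1/10)$ with $\dist(y_*,S)>4R$. Then choose $\e\le\e_0$ with $C_0\e\le\delta_\eta$ and $4C_0^2\e\le R$.

For each $T$ take a separated set of cardinality $N_T$ in \eqref{returns}. Keep its most populous part of diameter at most $\e$, and move the base point to an element of that part. This gives points $y_T$ in a fixed compact subset of $S$, and $e^{-\chi T}$-separated sets $\mathcal A_T\subset B(0,\e)$ with $\#\mathcal A_T\gg_\e N_T$, such that $u_Ay_T\in S$ and $a_Tu_Ay_T\in Q$ for $A\in\mathcal A_T$. By compactness there is a ball $Y=G_{\e/2}y$, with $y\in S$, such that the series \eqref{diverge} still diverges when restricted to those $T$ with $y_T\in Y$. Let $T_0$ be given by Proposition \ref{glue} for $Q$, $y$, $y_*$, $\delta=C_0\e$ and accuracy $\e/2$. Keeping the divergence, restrict further to large $T$ in one residue class modulo an integer greater than $T_0$.

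Let $x\in Y$, so that $x\in G_\e y_T$ for each remaining $T$. For $A\in\mathcal A_T$, compose the move $(A^*,T)$ from Lemma \ref{shadow} with the move from Proposition \ref{glue}. The composition ends in $Y$. As in the previous proof, the balls of these moves lie in $B(0,R)$, and they are disjoint for a fixed $T$.

They are also disjoint for $T<T'$. Indeed, if $\tilde A$ lies in a ball belonging to $T$, then the orbit of $u_{\tilde A}x$ comes within $2R$ of $y_*$ at a time $t\le T+T_0<T'$. If $\tilde A$ lies in a ball belonging to $T'$, then this orbit stays within $R+C_0^2\e+C_0\e\le2R$ of $S$ up to time $T'$.

By divergence, finitely many values of $T$ suffice to make $\sum_T\#\mathcal A_T\,e^{-h(T+T_0)}\ge2$. The resulting families are $(R,s)$-admissible for some $s>\dim\nu$ independent of $x$, and their traces lie in $G_{2\eta}S$. Lemma \ref{tree} with $Y_k=Y$ completes the proof.
\end{proof}

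\begin{proof}[Proof of Theorem \ref{general}]
Note first that $f^*=\sup_{\supp\nu}f$ on $\cG(\nu)$. So Theorem \ref{generic} gives $D_f(c)\ge\dim\nu$ for every large $\nu$ carried by $\{f\le c\}$.

Put $s=\lim_{c'\downarrow c}D_f(c')$. Corollary \ref{varcor}, applied to $F_k=\{f\le c+1/k\}$, gives a large measure $\nu$ with $\dim\nu\ge s$ whose support $S$ lies in $\{f\le c\}$. The function $z\mapsto\sup_{zS}f$ is continuous on the connected group $Z$. It is at most $c$ at the identity, and by Lemma \ref{dense} its supremum is $\max f>c$. Hence it equals $c$ at some $z$. The measure $z\nu$ is large and has the same entropy as $\nu$, and $f^*=c$ on $\cG(z\nu)$. By Theorem \ref{generic},
$$s\le\dim\nu\le\dim\{A\in O:f^*(A)=c\}\le D_f(c)\le s .$$
This proves the two equalities and the right continuity.

Finally, let $c'>c$. Since $f$ is uniformly continuous on $X$, we have $f\le c'$ on $G_{3\eta}S$ for small $\eta$. Also $S\ne X$, because $c<\max f$. Proposition \ref{strict} gives $D_f(c')>\dim\nu=D_f(c)$.
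\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f=\ell^d$, with $f(\infty)=0$. It is continuous on $\oX$ by Mahler's criterion, and $f^*=\Theta$ by \eqref{dani}. Proposition \ref{cusp} and Theorem \ref{generic} show that $D(c)>D_0$ for all $c>0$. So Theorem \ref{general} applies for $0<c<\theta$.

At $c=\theta$ the level set has full measure. At $c=0$ it is the set of singular matrices, which has dimension $D_0$ \cite{KKLM,DFSU} and is invariant under rational translations. If $\lim_{c\downarrow0}D(c)>D_0$, then Corollary \ref{varcor} would give a large measure carried by $\{\infty\}$, which is impossible. This proves (a) and (b).

For (c), take $\nu$ from Proposition \ref{cusp}, and choose $z\in Z$ with $\sup_{z\supp\nu}f=c$ as in the last proof. The support of $z\nu$ is compact, so all elements of $\cG(z\nu)$ are badly approximable.
\end{proof}

\section{Dimension estimates near the critical locus}\label{sec:top}

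\subsection{Measure estimates}
For arbitrary norms and small $r$ we have
\begin{equation}\label{rogers}
\mu(K_r)\ll r^2 .
\end{equation}
Indeed, let $v$ be a shortest vector of $\Lambda\in K_r$. For $t=2mr$ or $t=-2nr$, the vector $a_tv$ is longer than $\theta^{1/d}$, so a shortest vector of $a_t\Lambda$ is not proportional to it. Thus $\Lambda$ has two linearly independent vectors of length $\theta^{1/d}(1+O(r))$. They lie in a shell of volume $O(r)$. By Rogers' formula \cite{Ro}, valid for $d\ge3$, the mean number of linearly independent pairs in a set is the square of its volume. This gives \eqref{rogers}.

For the supremum norms put $\phi(r)=r^{(d^2+d-4)/2}(\log\frac1r)^{d(d-1)/2}$. Let $K_r'$ be the set of lattices in $K_r$ which meet $(1-\frac r{2d},1+\frac r{2d})\times(-\sqrt r,\sqrt r)^{d-1}$. By \cite[Theorem 1.3]{KSY} and \cite[\S2]{SY},
\begin{equation}\label{volume}
\mu(K_r)\asymp\mu(K_r')\asymp r\phi(r)\qquad\text{as }r\to0 .
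\end{equation}

We also need effective equidistribution \cite{KM}, \cite[\S2]{KMi1}. Applied to smoothed indicator functions, it gives a constant $C_1\ge\max(1,1/\chi)$ with the following property. Let $J_0\subset M$ be the cube $[0,1)^{mn}$. If $E\subset X$ is Borel, $0<\e<\frac12$, $\ell(x)\ge\e$ and $t\ge C_1\log\frac1\e$, then
\begin{equation}\label{effective}
\begin{aligned}
\Leb\{A\in J_0:a_tu_Ax\in E\}&\le\mu(G_\e E)+\e,\\
\Leb\{A\in J_0:a_tu_Ax\in G_\e E\}&\ge\mu(E)-\e .
\end{aligned}
\end{equation}

\subsection{The codimension}

\begin{proof}[Proof of Theorem \ref{top}]
Write $c=\theta e^{-dr}$ with $r$ small, so that $\theta-c\asymp r$. Put $\e=r^{2d^2}$, and choose $T\asymp\log\frac1r$ with $T\ge C_1\log\frac1\e$ and $e^{\chi T}\in\N$. Then $e^{-\chi T}\le\e$. Note that $a_tK_r\subset K_{r+|t|}$ and $G_\e K_r\subset K_{r+O(\e)}$.

\emph{The lower bound for $D(c)$.} We use the removal argument of Peres and Schlag \cite{PS}. Divide $J_0$ into cubes of side $e^{-\chi kT}$, called cubes of level $k$. Let $\mathcal B=K_r\cup\{\ell<\sqrt\e\}$. For $k\ge1$ let $H_k$ be the union of those cubes of level $k+2$ which contain some $A$ with $a_t\Lambda_A\in\mathcal B$ for some $t\in[kT,(k+1)T]$. Put $F_k=J_0\ssm\bigcup_{1\le j\le k}H_j$, with $F_k=J_0$ for $k\le0$.

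Let $J$ be a cube of level $k-1$ which meets $F_{k-1}$, and let $A_J$ be its lower corner. Then $J\subset F_{k-3}$ and $\ell(a_{(k-1)T}\Lambda_{A_J})\ge\e$. Every $A\in H_k$ satisfies $a_t\Lambda_A\in a_{[0,r]}G_{2\e}\mathcal B$ for one of the $O(T/r)$ times $t\in r\Z\cap[kT,(k+1)T+r]$. The $\e$-neighborhood of this target lies in $K_{3r}\cup\{\ell<2\sqrt\e\}$, and $\mu\{\ell<2\sqrt\e\}\ll\e$ by Siegel's mean value theorem. So \eqref{effective} gives $\Leb(H_k\cap J)\le p\Leb(J)$, where
$$p\ll\frac Tr\big(\mu(K_{3r})+\e\big).$$
By \eqref{rogers}, $p$ is small. Summing over $J$ gives $\Leb(F_k)\ge\Leb(F_{k-1})-p\Leb(F_{k-3})$, and by induction $\Leb(F_k)\ge(1-2p)\Leb(F_{k-1})$.

Apply Proposition \ref{entropy} to the normalized Lebesgue measures on the sets $F_k$, with $T_k=\lfloor kT\rfloor$, along a convergent subsequence. We obtain a large measure carried by $\{\ell^d\le c\}$, of dimension at least $mn-O(p/T)$. By Theorem \ref{generic},
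$$mn-D(c)\ll r^{-1}\big(\mu(K_{3r})+\e\big).$$
The right hand side is $O(r)$ in general, by \eqref{rogers}, and $O(\phi(r))$ for the supremum norms, by \eqref{volume}.

\emph{The upper bound for $D(c)$.} Now the norms are the supremum norms. We start with a disjointness argument from \cite{SY}. Put $E=K'_{r/2}$, so that $G_{2\e}E\subset K_{2r/3}$. Every lattice in $G_\e E$ has a nonzero vector whose first coordinate is at most $1+r$ and whose other coordinates are at most $\sqrt r$ in absolute value. For $4mr\le t\le\frac14\log\frac1r$, the image of this vector under $a_{-t}$ is shorter than $e^{-r}$. Therefore the events
$$\{A\in J_0:a_{T+4mrj}\,u_Ax\in G_\e E\},\qquad j\in\Z,\quad0\le4mrj\le\tfrac14\log\tfrac1r,$$
are pairwise disjoint. If $\ell(x)\ge\e$, then by \eqref{volume} and \eqref{effective} their union has measure at least $p'$, where $p'\asymp T\phi(r)$.

Rescaling gives the following. Let $J$ be a cube of side $e^{-\chi t}$ with $\ell(a_t\Lambda_{A_J})\ge\e$, and divide it into subcubes of side $e^{-\chi(t+3T)}$. Then a proportion at least $p'$ of the subcubes consist entirely of matrices whose orbits visit $K_{2r/3}$ during $[t,t+2T]$. Call these subcubes \emph{forbidden}.

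Apply Theorem KKLM with $\frac14$ in place of $\e$ and with $\beta=\frac12$. It gives a compact set $Q_1$, independent of $r$, such that outside a set of matrices of dimension at most $mn-\frac1{4\chi}$, the times $t$ with $a_t\Lambda_A\in Q_1$ have upper density at least $\frac12$. Let $A$ have this property. By Fatou's lemma there is $\tau\in[0,3T]$ such that the integers $k$ with $a_{\tau+3kT}\Lambda_A\in Q_1$ have upper density at least $\frac12$. After enlarging $Q_1$ we may take $\tau$ to be an integer. Let $J_k(A)$ be the cube containing $A$ in the grid of side $e^{-\chi(\tau+3kT)}$. For small $r$ and each of the above $k$, the previous paragraph applies to $J_k(A)$. If moreover $\Theta(A)\le c$, there is $k_0$ such that $J_k(A)$ is not forbidden for any $k>k_0$.

Fix $\tau$ and $k_0$. Define a measure $\sigma$ by giving each cube of the $k_0$th grid its Lebesgue measure, and then repeatedly dividing the mass of a cube equally among its subcubes which are not forbidden (or among all subcubes, if all are forbidden). For the matrices $A$ just described,
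$$\sigma(J_k(A))\ge(1-p')^{-k/3}\Leb(J_k(A))\qquad\text{for infinitely many }k.$$
By Billingsley's lemma they form a set of dimension at most $mn-p'/(9\chi T)$. There are countably many pairs $(\tau,k_0)$, so $mn-D(c)\gg\phi(r)$.
\end{proof}

\subsection{Unbounded orbits avoiding the critical locus}

\begin{proof}[Proof of Theorem \ref{folk}]
By Theorems \ref{top} and \ref{general} there are large measures $\nu$, with $\dim\nu$ arbitrarily close to $mn$, whose support $S$ is disjoint from $K_0$. Fix one, and let $s$ and $y\in S$ be as in the proof of Theorem \ref{generic}. We claim that there is $r>0$ with the following property:
\begin{equation}\label{loop}
\begin{gathered}
\text{for every }\e>0\text{ some orbit segment starts and ends in }G_\e y,\\
\text{avoids }K_r,\text{ and meets }\{\ell<\e\}.
\end{gathered}
\end{equation}

Assume this for the moment. In stage $j$ of the proof of Theorem \ref{generic}, apply Proposition \ref{glue} with an accuracy $\e$ much smaller than $\e_{j+1}$. Then append a move which shadows the segment \eqref{loop}, using Lemma \ref{shadow}. The added move has matrix $O(\e)$, ends in $G_{\e_{j+1}}y$, and has duration depending only on $j$. We include this duration in $T_0(j)$ and leave the rest of the construction unchanged. We get a set of dimension at least $s$ of matrices whose orbits are unbounded, accumulate at $y$, and eventually avoid $K_{r/2}$. These matrices are Dirichlet improvable, and neither badly approximable nor singular.

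It remains to prove \eqref{loop}. Call a lattice \emph{skew} if its dual has no nonzero vector on a coordinate axis. This property is invariant under the flow. By Haj\'os's theorem \cite{Ha}, every lattice in $K_0$ has a unipotent triangular basis up to a permutation of coordinates, so it is not skew.

Suppose that the dual of $x\in X$ has no nonzero vector on the last $n$ axes. The dual of $u_Ax$ consists of the vectors $(\xi,\eta-A^{\mathsf T}\xi)$, with $(\xi,\eta)$ in the dual of $x$. So $u_Ax$ is skew unless $A$ lies in a countable union of affine subspaces of dimension $mn-n<D_0$. The lower bound in Theorem \ref{generic} holds with $x$ in place of $\Z^d$, by the remark after Lemma \ref{tree}. Hence there is $A\in B(0,1)$ such that $u_Ax$ is skew and the set of limit points of its forward orbit in $X$ is $S$. Reversing time, which exchanges $m$ and $n$, gives the corresponding statement for $v_Bx$ and backward orbits.

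Fix a small $\rho$. Since $d\ge3$, a generic lattice containing $\rho e_d$ as a primitive vector is skew. Applying a suitable $v_B$, we get a skew lattice $x_1$ with the same primitive vector whose backward orbit has limit set $S$. Run the construction of Proposition \ref{cusp} at $x_1$, with $\beta=1$. By equidistribution we can choose matrices $A_T\to0$ such that $h_TN\bar\Lambda$ converges to a skew lattice in $\R^{d-1}$. Along a subsequence, $a_Tu_{A_T}x_1$ then converges to some $x_2\in X$. In the limit, the map $\pi$ forgets the $m$th coordinate and permutes the others. So by \eqref{quotient}, the dual of $x_2$ has no nonzero vector on the last $n$ axes. Choose $A$ for $x_2$ as in the previous paragraph.

The backward orbit of $x_1$ and the forward orbit of $u_Ax_2$ both accumulate at $y$. Their closures are disjoint from $K_0$, hence from $K_{2r}$ for some small $r>0$. Put $x_T'=u_{A_T+e^{-\chi T}A}\,x_1$. Then $x_T'\to x_1$ and $a_Tx_T'\to u_Ax_2$ along the subsequence. As in \eqref{short}, we have $\ell(a_tx_T')\ll\rho$ for $0\le t\le T$, and $\ell(a_{T/2}x_T')\to0$. Given $\e$, choose $t_1,t_2>0$ with $a_{-t_1}x_1$ and $a_{t_2}u_Ax_2$ in $G_\e y$. For large $T$ in the subsequence, the segment $\{a_tx_T':-t_1\le t\le T+t_2\}$ satisfies \eqref{loop}.
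\end{proof}

\begin{thebibliography}{BGMRV}
\bibitem[AW]{AW} A. Agin and B. Weiss, \emph{The Dirichlet spectrum}, arXiv:2412.05858.
\bibitem[AS]{AS} R. Akhunzhanov and D. Shatskov, \emph{On two-dimensional Dirichlet spectrum}, Mosc. J. Comb. Number Theory 3 (2013).
\bibitem[BGMRV]{BGMRV} V. Beresnevich, L. Guan, A. Marnat, F. Ram\'irez and S. Velani, \emph{Dirichlet is not just bad and singular}, Adv. Math. 401 (2022).
\bibitem[Bo]{Bo} R. Bowen, \emph{Topological entropy for noncompact sets}, Trans. Amer. Math. Soc. 184 (1973).
\bibitem[Br]{Br} M. Brin, \emph{Topological transitivity of one class of dynamic systems and flows of frames on manifolds of negative curvature}, Funct. Anal. Appl. 9 (1975).
\bibitem[Ch]{Ch} Y. Cheung, \emph{Hausdorff dimension of the set of singular pairs}, Ann. of Math. 173 (2011).
\bibitem[CC]{CC} Y. Cheung and N. Chevallier, \emph{Hausdorff dimension of singular vectors}, Duke Math. J. 165 (2016).
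\bibitem[DM]{DM} S. G. Dani and G. A. Margulis, \emph{Limit distributions of orbits of unipotent flows and values of quadratic forms}, Adv. Soviet Math. 16 (1993).
\bibitem[DFSU]{DFSU} T. Das, L. Fishman, D. Simmons and M. Urba\'nski, \emph{A variational principle in the parametric geometry of numbers}, Adv. Math. 437 (2024).
\bibitem[DS]{DS} H. Davenport and W. M. Schmidt, \emph{Dirichlet's theorem on diophantine approximation II}, Acta Arith. 16 (1970).
\bibitem[EK]{EK} M. Einsiedler and A. Katok, \emph{Invariant measures on $G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. 56 (2003).
\bibitem[EL]{EL} M. Einsiedler and E. Lindenstrauss, \emph{Diagonal actions on locally homogeneous spaces}, Clay Math. Proc. 10 (2010).
\bibitem[Ha]{Ha} G. Haj\'os, \emph{\"Uber einfache und mehrfache Bedeckung des $n$-dimensionalen Raumes mit einem W\"urfelgitter}, Math. Z. 47 (1941).
\bibitem[KKLM]{KKLM} S. Kadyrov, D. Kleinbock, E. Lindenstrauss and G. A. Margulis, \emph{Singular systems of linear forms and non-escape of mass in the space of lattices}, J. Anal. Math. 133 (2017).
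\bibitem[KM]{KM} D. Kleinbock and G. A. Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. Ser. 2, 171 (1996).
\bibitem[KMi1]{KMi1} D. Kleinbock and S. Mirzadeh, \emph{Dimension estimates for the set of points with non-dense orbit in homogeneous spaces}, Math. Z. 295 (2020).
\bibitem[KMi2]{KMi2} D. Kleinbock and S. Mirzadeh, \emph{On the dimension drop conjecture for diagonal flows on the space of lattices}, Adv. Math. 425 (2023).
\bibitem[KR]{KR} D. Kleinbock and A. Rao, \emph{Abundance of Dirichlet-improvable pairs with respect to arbitrary norms}, Mosc. J. Comb. Number Theory 11 (2022).
\bibitem[KSY]{KSY} D. Kleinbock, A. Str\"ombergsson and S. Yu, \emph{A measure estimate in geometry of numbers and improvements to Dirichlet's theorem}, Proc. Lond. Math. Soc. 125 (2022).
\bibitem[KW]{KW} D. Kleinbock and N. Wadleigh, \emph{A zero-one law for improvements to Dirichlet's theorem}, Proc. Amer. Math. Soc. 146 (2018).
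\bibitem[KY]{KY} D. Kleinbock and S. Yu, \emph{A dynamical Borel--Cantelli lemma via improvements to Dirichlet's theorem}, Mosc. J. Comb. Number Theory 9 (2020).
\bibitem[LY]{LY} F. Ledrappier and L.-S. Young, \emph{The metric entropy of diffeomorphisms II}, Ann. of Math. 122 (1985).
\bibitem[Mo]{Mo} C. G. Moreira, \emph{Geometric properties of the Markov and Lagrange spectra}, Ann. of Math. 188 (2018).
\bibitem[PS]{PS} Y. Peres and W. Schlag, \emph{Two Erd\H os problems on lacunary sequences: chromatic number and Diophantine approximation}, Bull. Lond. Math. Soc. 42 (2010).
\bibitem[Ra]{Ra} M. Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991).
\bibitem[Ro]{Ro} C. A. Rogers, \emph{Mean values over the space of lattices}, Acta Math. 94 (1955).
\bibitem[Sc]{Sc} J. Schleischitz, \emph{Exact uniform approximation and Dirichlet spectrum in dimension at least two}, Selecta Math. 29 (2023).
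\bibitem[Si]{Si} D. Simmons, \emph{A Hausdorff measure version of the Jarn\'ik--Schmidt theorem in Diophantine approximation}, Math. Proc. Cambridge Philos. Soc. 164 (2018).
\bibitem[SY]{SY} A. Str\"ombergsson and S. Yu, \emph{A zero-one law for improvements to Dirichlet's theorem in arbitrary dimension}, arXiv:2602.16258.
\bibitem[Wa]{Wa} P. Walters, \emph{An introduction to ergodic theory}, Springer, 1982.
\bibitem[YZ]{YZ} B. Yang and T. Zhu, \emph{Exponent of convergence for Hausdorff dimension of Dirichlet-improvable vectors}, arXiv:2609.35009.
\end{thebibliography}

\end{document}
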